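\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Hilbert's problem for differential forms]{Hilbert's nineteenth problem and De Giorgi's theorem in calculus of variations with differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Differential forms; singular minimizers; De Giorgi--Nash theorem; variable exponent}
\subjclass[2020]{49N60, 35J50, 35B65, 58A10}

\begin{document}

\begin{abstract}
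We find all dimensions and degrees in which the two basic regularity theorems of scalar calculus of variations hold for $k$-forms $\omega$ in $\R^N$. Minimizers of all smooth uniformly convex functionals of $d\omega$ have smooth $d\omega$ if and only if $k\in\{0,N-2,N-1\}$. In every other degree, starting with $1$-forms in $\R^4$, the differential can be unbounded. The construction also gives non-Lipschitz minimizers from $\R^3$ to $\R^2$, which are the smallest possible dimensions. For the isotropic energy $\int a(x)|d\omega|^p$ with a measurable coefficient we determine all $N,k,p$ for which minimizers are H\"older continuous up to a closed form. In the remaining cases they can be unbounded in every gauge.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the regularity of minimizers of convex functionals
\begin{equation}\label{F}
\mathcal F(\omega)=\int_\Omega f(x,d\omega)\,dV,
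\end{equation}
where $\Omega\subset\R^N$, $N\ge2$, and $\omega$ is a differential $k$-form, $0\le k\le N-1$. The case $k=0$ is the scalar case. The energy does not change when a closed form is added to $\omega$. A regularity statement therefore concerns either $d\omega$ or a suitably chosen potential of $d\omega$.

Variational problems with forms are treated by Csat\'o, Dacorogna and Kneuss \cite{CDK} and by Bandyopadhyay, Dacorogna and Sil \cite{BDS}. Uhlenbeck \cite{Uhl} and Hamburger \cite{Ham} proved that $d\omega$ is H\"older continuous for $f=|d\omega|^p$. Sil \cite{Sil} admitted Dini continuous coefficients, and Beck and Stroffolini \cite{BecStr} obtained partial regularity for general systems. For the curl operator in $\R^3$ with rough coefficients see Kang and Kim \cite{KK} and Alberti \cite{Alb}.

Balci and Surnachev \cite{BS} studied isotropic non-autonomous integrands $\Phi(x,|d\omega|)$. They constructed examples of the Lavrentiev gap and pointed out that this class lacked a regularity theory. The sharp range for the absence of the gap in the scalar double phase model has since been completed by H\"ast\"o and Ok \cite{HO}. Linear Hodge theory with log-H\"older exponents was developed by Balci, Sil and Surnachev \cite{BSS}.

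In the scalar case regularity rests on two theorems. The first is the H\"older continuity of minimizers for measurable coefficients, due to De Giorgi \cite{DG} and Nash \cite{Nash}. The second is its consequence, the smoothness of minimizers of smooth uniformly convex functionals, which answers Hilbert's nineteenth problem.

For maps $\R^n\to\R^M$ the second theorem holds if $n=2$ or $M=1$. Ne\v cas \cite{Nec} showed that it fails in high dimensions. \v Sver\'ak and Yan \cite{SY} found non-Lipschitz minimizers for $(n,M)=(3,5)$ and $(4,3)$. Mooney and Savin \cite{MS} found a Lipschitz minimizer which is not $C^1$ for $(n,M)=(3,2)$. A survey is given in \cite{Moo}. Forms lie between the scalar and the vectorial setting, and we decide exactly when each of the two theorems holds for them.

We now state the main results. An autonomous integrand $f$ is called \emph{regular} if $f\in C^\infty$ and $cI\le D^2f\le CI$ with $c>0$.

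\begin{mainthm}\label{A}
If $k\in\{0,N-2,N-1\}$, then $d\omega$ is smooth for every regular integrand $f$ and every local minimizer $\omega$ of $\int f(d\omega)\,dV$.

If $1\le k\le N-3$, then there are a regular integrand $f$, a number $\eps>0$ and a minimizer $\omega$ in the unit ball such that
$$
|d\omega|\approx(x_1^2+x_2^2+x_3^2)^{-\eps/2}.
$$
\end{mainthm}

\begin{mainthm}\label{B}
There are a regular integrand $f$ on $\R^{2\times3}$ and a number $\eps>0$ such that $\int_{B_1}f(\nabla U)\,dV$ has a nonzero minimizer $U:\R^3\to\R^2$ which is homogeneous of degree $1-\eps$. Hence minimizers $\R^n\to\R^M$ are locally Lipschitz for all regular integrands if and only if $n\le2$ or $M=1$.
\end{mainthm}

The next two theorems concern the isotropic class of \cite{BS}. By a \emph{coefficient} we mean a positive measurable function $a$ such that $a$ and $1/a$ are bounded.

\begin{mainthm}\label{C}
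Let $1<p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every coefficient $a$ and every local minimizer $\omega$ of $\int a(x)|d\omega|^p\,dV$, the form $d\omega$ has locally a H\"older continuous potential.
\item[(ii)] The same holds with ``bounded'' in place of ``H\"older continuous''.
\item[(iii)] Either $k\in\{0,N-1\}$, or $k=N-2$ and $p\ge2$, or $p\ge N$.
\end{enumerate}
Moreover, let $1\le k\le N-3$, $1<p<\infty$ and $\beta<N/p$. Then there are a coefficient, a minimizer and radii $r_j\to0$ with $\fint_{B_{r_j}}|d\omega|\ge r_j^{-\beta}$.
\end{mainthm}

Every form in $L^p$ has averages $O(r^{-N/p})$. So in the intermediate degrees minimality gives no improvement of this exponent that is independent of the coefficient.

\begin{mainthm}\label{D}
Let $1\le k\le N-2$ and $1<p_0<N-k$. There are a ball $B$ centred at the origin, a log-H\"older continuous exponent $p(\cdot)$ with $p(0)=p_0$, and a minimizer $\omega$ of $\int_B p(x)^{-1}|d\omega|^{p(x)}\,dV$ such that no potential of $d\omega$ is bounded near the origin.
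\end{mainthm}

For $k=0$ such minimizers are H\"older continuous by Alkhutov's theorem \cite{Alk}. None of our integrands has a Lavrentiev gap, so these singularities differ in nature from those in \cite{BS}.

The positive statements in Theorems \ref{A} and \ref{C} follow quickly from classical results, and the contribution of this paper is the examples. For $N\ge5$, a minimizer with bounded discontinuous $d\omega$ can be deduced from \cite{MS} by adding variables and using duality. This does not reach $N=4$, and it does not give unbounded $d\omega$. The exponent $\eps$ in Theorems \ref{A} and \ref{B} is small, and we do not determine its best value.

From Mooney and Savin we take the idea of adding two scalar blocks which are strictly convex on complementary parts of the sphere. The new feature is that the second block carries a large constant field whose amplitude drifts with the scale. The drift supplies convexity at the poles and makes the gradient unbounded. For Theorem \ref{C} we use lamination, in the spirit of Milton and Cherkaev \cite{MC} and Faraco \cite{Far}. We combine it with forms that have no linear factor, which are available only in the intermediate degrees. Theorem \ref{D} uses the one saddle point geometry of Zhikov \cite{Zhi} in the version for forms from \cite{BS}.

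\medskip
\textbf{Structure of the paper.} Section \ref{s2} fixes the notation and treats the regular cases. In Section \ref{s3} we construct the fields for the autonomous examples. In Section \ref{s4} we construct scalar coefficients which concentrate energy. Section \ref{s5} applies these constructions and proves the main theorems.

\section{Differential forms and minimizers}\label{s2}

\subsection{Notation}
We write $m=k+1$ and $p'=p/(p-1)$. The symbols $\ast$, $\iota$ and $\delta=-\sum_i\iota_{e_i}\partial_i$ denote the Hodge star, the interior product and the codifferential. Thus $F\wedge\ast D=\langle F,D\rangle\,dV$, and $D$ is coclosed exactly when $\ast D$ is closed. A constant $m$-form satisfies $d(\iota_xF)=mF$. A unit vector $\xi$, identified with a $1$-form, splits a form orthogonally:
$$
F=F_n+F_t,\qquad F_n=\xi\wedge\iota_\xi F,\qquad F_t=\iota_\xi(\xi\wedge F).
$$

A form $\omega$ of locally finite energy is a local minimizer if no perturbation in $C_0^\infty$ lowers its energy. By convexity this holds if and only if the flux $D=\nabla_Ff(x,d\omega)$ is coclosed. For the integrands of this paper, mollification extends minimality to all compactly supported perturbations of finite energy. A closed form in $L^p$ on a ball has a potential in $W^{1,p}$ \cite{IL}, so we often work with $F=d\omega$ directly.

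\begin{lemma}\label{pot}
Let $F$ be a closed, locally integrable $m$-form.
\begin{enumerate}
\item[(a)] If $\fint_{B_r(x)}|F|\le Cr^{\sigma-1}$ locally uniformly, with $0<\sigma<1$, then $F$ has locally a potential in $C^{0,\sigma}$.
\item[(b)] If $\limsup_{r\to0}r^{1-N}\bigl|\int\chi(x/r)F\,dV\bigr|=\infty$ for some $\chi\in C_0^\infty(B_1)$, then no potential of $F$ is bounded near the origin.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\chi$ be a cutoff and let $w$ be the Newtonian potential of $\chi F$, so that $(d\delta+\delta d)w=\chi F$. By Morrey's estimate for potentials, $\delta w\in C^{0,\sigma}_{\rm loc}$. The form $dw$ is the Newtonian potential of $d\chi\wedge F$. Hence $F-d\delta w$ is smooth and closed in the interior of $\{\chi=1\}$, and it has locally a smooth potential there.

(b) Write $F=d\omega$ and integrate by parts.
\end{proof}

\subsection{The regular cases}

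\begin{proposition}\label{reg}
The first assertion of Theorem \ref{A} holds, and {\rm(iii)} implies {\rm(i)} in Theorem \ref{C}.
\end{proposition}

\begin{proof}
For $k=0$ both claims are classical, see \cite{Giu}. For $k=N-1$ the flux is a coclosed $N$-form, so it is locally constant. Then $d\omega$ is locally constant in Theorem \ref{A} and locally bounded in Theorem \ref{C}.

Let $k=N-2$. Locally $\ast D=dv$ for a function $v$. The form $F=\nabla_Df^*(x,D)$ is closed, where $f^*$ is the convex conjugate. This says that $v$ is a local minimizer of $\int f^*(x,\ast^{-1}dv)\,dV$. If $f$ is regular, so is $f^*$, and therefore $v$ and $F$ are smooth. If $f=a|F|^p/p$, then $f^*=a^{1-p'}|D|^{p'}/p'$. The H\"older continuity of $v$ and Caccioppoli's inequality give, for some $\sigma>0$,
$$
\fint_{B_r}|F|^p\le C\fint_{B_r}|dv|^{p'}\le Cr^{-p'(1-\sigma)} .
$$
For $p\ge2$ we have $p'\le p$, and Lemma \ref{pot}(a) applies.

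Finally let $p\ge N$. Caccioppoli's inequality, the Sobolev--Poincar\'e inequality for forms \cite{IL} and Gehring's lemma give $F\in L^q_{\rm loc}$ for some $q>p$. Since $q>N$, Lemma \ref{pot}(a) applies again.
\end{proof}

\section{Convex pairs}\label{s3}

\subsection{From a pair of fields to an integrand}
We start with a conditional statement. It is a homogeneous version of known extension results for strictly convex submanifolds, compare \cite{Gho,MS}.

\begin{definition}
A pair of smooth maps $Z,\Sigma:S^2\to\R^d$ is \emph{convex} if, with $H=Z\cdot\Sigma$ and some $c>0$,
\begin{equation}\label{conv}
0<\Sigma(\theta)\cdot Z(\theta')\le\sqrt{H(\theta)H(\theta')}-c|\theta-\theta'|^2\qquad\text{for all }\theta,\theta'\in S^2 .
\end{equation}
\end{definition}

\begin{proposition}\label{ext}
For a convex pair there is a regular integrand $f$ on $\R^d$ with $\nabla f(tZ(\theta))=t\Sigma(\theta)$ for all $\theta\in S^2$ and $t\ge1$.
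\end{proposition}

\begin{proof}
Put $z=Z/\sqrt H$ and $\sigma=\Sigma/\sqrt H$. Then $\sigma(\theta)\cdot z(\theta)=1$ and $0<\sigma(\theta)\cdot z(\theta')\le1-c|\theta-\theta'|^2$, with a new $c>0$. Consider the uniformly positive definite quadratic forms
$$
q_\theta(P)=\tfrac12(\sigma(\theta)\cdot P)^2+\tfrac\mu2\bigl|P-(\sigma(\theta)\cdot P)z(\theta)\bigr|^2 .
$$
At $P=z(\theta')$ the last term is at most $C\mu|\theta-\theta'|^2$. For small $\mu>0$ we therefore have
$$
q_\theta(z(\theta'))\le\tfrac12-\tfrac c4|\theta-\theta'|^2,\qquad q_{\theta'}(z(\theta'))=\tfrac12 .
$$
So $\theta\mapsto q_\theta(z(\theta'))$ has a unique maximum, at $\theta'$, and this maximum is nondegenerate.

The function $f_0=\max_\theta q_\theta$ is $2$-homogeneous and uniformly convex. By the implicit function theorem it is smooth in an open cone $K$ containing $z(S^2)$. Moreover $\nabla f_0(z(\theta))=\nabla q_\theta(z(\theta))=\sigma(\theta)$.

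Let $\tilde f_0$ be the average of $f_0(R\,\cdot)$ over $R\in SO(d)$ with a smooth probability density concentrated near the identity. It is $2$-homogeneous, smooth outside the origin, and has the same lower convexity bound as $f_0$. As the density concentrates, $\tilde f_0\to f_0$ in $C^2_{\rm loc}(K)$. Take a $0$-homogeneous cutoff $\chi$ supported in $K$ and equal to $1$ near $z(S^2)$. If the density is concentrated enough, $f_1=\tilde f_0+\chi(f_0-\tilde f_0)$ is uniformly convex. It is smooth outside the origin, and its Hessian is bounded by homogeneity.

Finally put $f=f_1+\chi_0(\tilde f_1-f_1)$. Here $\tilde f_1$ is a fine mollification of $f_1$, and the cutoff $\chi_0$ equals $1$ near the origin and is supported in $\{|P|<\min|Z|\}$. This $f$ is regular and has the required gradient.
\end{proof}

\subsection{Basic fields}
In the rest of this section $x\in\R^3$, $r=|x|$ and $\theta=x/r=(\theta_\perp,s)$. For $g,h\in C^\infty[-1,1]$ we define fields on $S^2$ by
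\begin{equation}\label{XY}
\begin{aligned}
X_\eps[g]&=r^{\eps}\,\nabla\bigl(r^{1-\eps}g(s)\bigr)=g'e_3+\bigl((1-\eps)g-sg'\bigr)\theta,\\
Y_\eps[h]&=r^{\eps}\curl\bigl(r^{-\eps}h(s)\,e_3\times x\bigr)=(2-\eps)h\,e_3+\bigl(\eps sh-(1-s^2)h'\bigr)\theta .
\end{aligned}
\end{equation}
For $\eps<1$, the field $r^{-\eps}X_\eps[g]$ is a gradient and $r^{-\eps}Y_\eps[h]$ is divergence free, in the sense of distributions in $\R^3$.

We call a field of the form $a(s)e_3+b(s)\theta$ \emph{meridian}. For two meridian fields the $1$-form $Y\cdot dX$ on $S^2$ is a function of $s$ times $ds$, so it is exact. We may thus define
$$
L(X,Y)\,ds=X\cdot dY-Y\cdot dX,\qquad
\cB[X,Y](\theta,\theta')=\int_\theta^{\theta'}\bigl(Y-Y(\theta)\bigr)\cdot dX ,
$$
where the integral is taken along any path. The expression $\cB$ is bilinear and does not change when constants are added to $X$ or $Y$. It satisfies
\begin{equation}\label{Bb}
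|\cB[X,Y]|\le C\|X\|_{C^1}\|Y\|_{C^1}|\theta-\theta'|^2,\qquad \cB[X,X]=\tfrac12|X(\theta)-X(\theta')|^2 .
\end{equation}
By \eqref{XY}, the coefficient of $g''$ in $L(X_\eps[g],Y_\eps[h])$ is
\begin{equation}\label{lead}
-(2-\eps)(1-s^2)h .
\end{equation}

Let $P_\eps(s)={}_2F_1(\eps-1,2-\eps;1;\frac{1-s}2)$ be the Legendre function of degree $1-\eps$. It is smooth in $(\eps,s)$ for $-1<s\le1$, and
$$
((1-s^2)P_\eps')'+(1-\eps)(2-\eps)P_\eps=0,\qquad P_\eps(1)=1,\qquad P_0(s)=s .
$$
Put $Q_\eps=P_\eps'/(2-\eps)$, so that $Q_0=\frac12$. The equation gives
\begin{equation}\label{harm}
X_\eps[P_\eps]=Y_\eps[Q_\eps].
\end{equation}
The quotients $\hat P_\eps=(P_\eps-P_0)/\eps$ and $\hat Q_\eps=(Q_\eps-Q_0)/\eps$ are smooth up to $\eps=0$. The function $\hat P_0$ solves $((1-s^2)\hat P_0')'+2\hat P_0=3s$ with $\hat P_0(1)=0$, which gives
\begin{equation}\label{P0}
\hat P_0(s)=1-s-s\log\tfrac{1+s}2 .
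\end{equation}

\subsection{The equatorial block}
Let $\tau=s/\sqrt{1-s^2}$. The \emph{caps} are the sets $\{\tau>\frac12\}$ and $\{\tau<-\frac12\}$, poles included. The next lemma plays the role of the scalar building block in \cite{MS}.

\begin{lemma}\label{eq}
There are an even $g_0$ and an odd $h_0$ in $C^\infty[-1,1]$ with the following properties. Near $s=1$ we have $g_0=c_1P_0$ and $h_0=c_2Q_0$ with constants $c_1,c_2$. The function $\cB_0=\cB[X_0[g_0],Y_0[h_0]]$ is nonnegative. There is $c_0>0$ such that $\cB_0\ge c_0|\theta-\theta'|^2$ unless $\theta$ and $\theta'$ lie in the same cap.
\end{lemma}

\begin{proof}
Let $w\ge0$ be smooth and even, equal to $1$ on $[-1,1]$, nonincreasing on $[0,\infty)$ and supported in $[-2,2]$. Put $W(t)=\int_0^tw$.

Let $A=A_0-A_1$, where $A_0,A_1\ge0$ are smooth and even, $\{A_0>0\}=(-1,1)$, and $A_1$ is supported in $\{32\le|t|\le64\}$. We normalize them by
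$$
\mu:=\int_0^\infty tA_0\,dt,\qquad\int_0^\infty tA_1\,dt=2\mu .
$$
Define $U$ by $U''=-A$, $U(0)=\mu$, $U'(0)=0$. Then
$$
R(t):=U-tU'=\mu+\int_0^{|t|}t'A(t')\,dt'
$$
is nonnegative, is at least $\mu$ on $[-1,1]$, and vanishes for $|t|\ge64$. Set $g_0=\sqrt{1-s^2}\,U(\tau)$ and $h_0=-W(\tau)$. These functions have the required parity and the required form near the poles. With $e=\theta_\perp/|\theta_\perp|$,
$$
X_0[g_0]=R(\tau)e+U'(\tau)e_3,\qquad Y_0[h_0]=w(\tau)e+\bigl(\tau w(\tau)-2W(\tau)\bigr)e_3 .
$$

By continuity it suffices to consider points other than the poles. Let $\theta,\theta'$ have coordinates $(\tau,e)$ and $(\tau',e')$. By reflection we may assume $\tau\le\tau'$. Integrating first along a meridian and then along a parallel, we get
\begin{gather*}
\cB_0=\int_\tau^{\tau'}A(t)\,b(t)\,dt+w(\tau)R(\tau')(1-e\cdot e'),\\
b(t)=2\bigl(W(t)-W(\tau)\bigr)-(t-\tau)w(\tau).
\end{gather*}
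If $|t|\le1$ and $t>\tau$, then $w\ge w(\tau)$ on $[\tau,t]$. Hence $b(t)\ge W(t)-W(\tau)$ where $A_0\ne0$.

Now let $t>\tau$ lie in the support of $A_1$. If $t<0$, then $b(t)=0$. If $t>0$ and $\tau\ge0$, then $b(t)\le0$, because $W(t)-W(\tau)\le(2-\tau)_+w(\tau)$. In the remaining case $\tau<0$ and $\tau'\ge32$. Then $b\le8$, and
$$
\int_\tau^{\tau'}A_1b\,dt\le8\int_0^\infty A_1\,dt\le\frac\mu2\le\frac12\int_\tau^{\tau'}A_0(t)\bigl(W(t)-W(\tau)\bigr)\,dt .
$$
So in all cases
$$
\cB_0\ge\frac12\int_\tau^{\tau'}A_0(t)\bigl(W(t)-W(\tau)\bigr)\,dt+w(\tau)R(\tau')(1-e\cdot e')\ge0 .
$$
If $\tau,\tau'\in[-\frac34,\frac34]$, the two terms control $|\tau-\tau'|^2$ and $|e-e'|^2$. Otherwise, if the points are not in the same cap, $[\tau,\tau']$ contains $[\frac12,\frac34]$ or $[-\frac34,-\frac12]$. The first term is then bounded below by a positive constant.
\end{proof}

Fix an even smooth $\chi:[-1,1]\to[0,1]$ which vanishes near $0$ and equals $1$ for $|s|\ge\frac14$. The first block is
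\begin{equation}\label{b1}
X^1=X_\eps\bigl[g_0+c_1\chi\,(P_\eps-P_0)(|s|)\bigr],\qquad
Y^1=Y_\eps\bigl[h_0+c_2\chi\operatorname{sgn}(s)\,(Q_\eps-Q_0)(|s|)\bigr].
\end{equation}
The function $L(X^1,Y^1)$ is odd in $s$. By \eqref{harm} it vanishes in a neighbourhood of $s=\pm1$ which does not depend on $\eps$.

\subsection{The drifting block}
Given $g$ and $h$, we put
$$
\xi=X_\eps[g]-s\theta,\qquad \zeta=Y_\eps[h]+\tfrac12(s\theta-e_3).
$$
These fields are chosen so that
\begin{equation}\label{drift}
X_\eps[s+\eps g]=e_3+\eps\xi,\qquad Y_\eps[\tfrac12+\eps h]=e_3+\eps\zeta .
\end{equation}
We denote their vertical components by $\xi_3,\zeta_3$ and their horizontal parts by $\xi_\perp,\zeta_\perp$.

\begin{lemma}\label{dr}
Let $\nu\in\R$. For small $|\eps|$ there are an odd $g$ and an even $h$, smooth in $(\eps,s)$ for $s\in[-1,1]$, such that
\begin{equation}\label{ode}
(\zeta_3-\xi_3)'+\eps L(\xi,\zeta)=\eps\nu\,L(X^1,Y^1).
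\end{equation}
At $\eps=0$ the fields do not depend on $\nu$, we have $\xi_3=\zeta_3$ on $S^2$, and
\begin{equation}\label{stereo}
\xi_\perp=\zeta_\perp=\operatorname{sgn}(s)\frac{\theta_\perp}{1+|s|}\qquad\text{for }|s|\ge\tfrac14 .
\end{equation}
\end{lemma}

\begin{proof}
Put $b=1-\chi$ and $h=\chi\,\hat Q_\eps(|s|)+\lambda b$, with a real parameter $\lambda$. For $\eps\neq0$ the left side of \eqref{ode} equals $\eps^{-1}L(e_3+\eps\xi,e_3+\eps\zeta)$. So \eqref{ode} is a linear inhomogeneous second order equation for $g$, whose coefficients are smooth in $(\eps,\lambda,s)$. By \eqref{lead} its leading coefficient is $-(2-\eps)(1-s^2)(\frac12+\eps h)$. This does not vanish on $(-1,1)$ when $\lambda$ is bounded and $\eps$ is small.

For $g=\hat P_\eps$ and $s\ge\frac14$ we have $\xi=\zeta$, by \eqref{harm}. Hence $\hat P_\eps$ solves \eqref{ode} near $s=1$. Continue it to a solution $g_{\eps,\lambda}$ on $(-1,1]$. The equation is invariant under $g(s)\mapsto-g(-s)$. By uniqueness, $g_{\eps,\lambda}$ is therefore odd as soon as $g_{\eps,\lambda}(0)=0$, and it is then smooth on $[-1,1]$.

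It remains to choose $\lambda$. At $\eps=0$ the equation and the data near $s=1$ give $\xi_3=\zeta_3$. So $g_{0,\lambda}$ is affine in $\lambda$, and by \eqref{XY} the function $y=\partial_\lambda g_{0,\lambda}$ satisfies
$$
sy+(1-s^2)y'=2b-s(1-s^2)b',\qquad y=0\ \text{ near }s=1 .
$$
This can be written as $\bigl((y+sb)(1-s^2)^{-1/2}\bigr)'=3b(1-s^2)^{-3/2}$. Therefore
$$
y(0)=-3\int_0^1b\,(1-s^2)^{-3/2}\,ds\ne0 .
$$
Thus $g_{0,\lambda}(0)=0$ for exactly one $\lambda$. The implicit function theorem gives a smooth $\lambda(\eps)$ with $g_{\eps,\lambda(\eps)}(0)=0$.

At $\eps=0$ the equation does not involve $\nu$, and $g=\hat P_0$ for $s\ge\frac14$. There $\xi=\zeta$, and \eqref{P0} gives
$$
\xi_\perp=(\hat P_0-s\hat P_0'-s)\theta_\perp=\frac{\theta_\perp}{1+s}.
$$
The case $s\le-\frac14$ follows by parity.
\end{proof}

\subsection{The combined pair}
For $\kappa,\eps>0$ the second block is
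\begin{equation}\label{b2}
X^2=\kappa(\eps^{-1}e_3+\xi),\qquad Y^2=\kappa(\eps^{-1}e_3+\zeta).
\end{equation}
By \eqref{drift} these fields are again of the types $X_\eps[\cdot]$ and $Y_\eps[\cdot]$.

\begin{theorem}\label{tool}
In each of the following two cases one can choose $\kappa>0$, $\nu\in\R$ and $\eps\in(0,\frac12)$ so that the pair $Z,\Sigma:S^2\to\R^6$ is convex:
\begin{enumerate}
\item[(I)] $Z=(X^1,X^2)$ and $\Sigma=(Y^1,Y^2)$;
\item[(II)] $Z=(X^1,Y^2)$ and $\Sigma=(Y^1,X^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (I) take $\nu=-\kappa^{-2}$. Then \eqref{ode} says that $L(X^1,Y^1)+L(X^2,Y^2)=0$. In case (II) take $\nu=\kappa^{-2}$, which gives $L(X^1,Y^1)+L(Y^2,X^2)=0$. In both cases $Z\cdot d\Sigma=\Sigma\cdot dZ$, and hence
\begin{equation}\label{lag}
dH=2\,\Sigma\cdot dZ .
\end{equation}
We continue with case (I). In case (II) one exchanges $\xi$ and $\zeta$ below, and the conclusions of Lemma \ref{dr} at $\eps=0$ are symmetric in these two fields.

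Integration of \eqref{lag} gives
$$
\tfrac12\bigl(H(\theta)+H(\theta')\bigr)-\Sigma(\theta)\cdot Z(\theta')=\cB[X^1,Y^1]+\kappa^2\cB[\xi,\zeta].
$$
Fix $\kappa$ and let $\eps\to0$, and mark the values at $\eps=0$ by a superscript $0$. We have
$$
H=\kappa^2\eps^{-2}\bigl(1+\eps(\xi_3+\zeta_3)+O(\eps^2)\bigr),\qquad\text{so}\qquad\sqrt H=\kappa\eps^{-1}+\kappa\xi_3^0+O(\eps),
$$
with remainders measured in $C^1(S^2)$. Since $\xi^0_3=\zeta^0_3$, we also have
$$
\cB[\xi^0,\zeta^0]=\cB[\xi^0_\perp,\zeta^0_\perp]+\tfrac12\bigl(\xi_3^0(\theta)-\xi_3^0(\theta')\bigr)^2 .
$$
Subtract $\frac12(\sqrt{H(\theta)}-\sqrt{H(\theta')})^2$ from the integrated identity and use \eqref{Bb}. The vertical terms cancel, and we obtain
\begin{equation}\label{key}
\sqrt{H(\theta)H(\theta')}-\Sigma(\theta)\cdot Z(\theta')=\cB_0+\kappa^2\cB[\xi_\perp^0,\zeta_\perp^0]+O(\eps)|\theta-\theta'|^2 .
\end{equation}

By \eqref{Bb}, $|\cB[\xi^0_\perp,\zeta^0_\perp]|\le C_0|\theta-\theta'|^2$, where $C_0$ does not depend on $\kappa$. Choose $\kappa^2=c_0/(2C_0)$. If the two points are not in the same cap, Lemma \ref{eq} shows that the first two terms on the right of \eqref{key} add up to at least $\frac12c_0|\theta-\theta'|^2$.

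Suppose the points are in the same cap. We join them inside the cap, where $|s|>\frac14$. The map \eqref{stereo} is a stereographic projection there, so it is bi-Lipschitz, and
$$
\cB[\xi^0_\perp,\zeta^0_\perp]=\tfrac12|\xi^0_\perp(\theta)-\xi^0_\perp(\theta')|^2\ge c|\theta-\theta'|^2 .
$$
Also $\cB_0\ge0$. So in both situations the upper bound in \eqref{conv} holds for small $\eps$. The lower bound holds because $\Sigma(\theta)\cdot Z(\theta')=\kappa^2\eps^{-2}(1+O(\eps))$.
\end{proof}

\section{Concentration by scalar coefficients}\label{s4}

In this section $2\le m\le N-2$, $1<p<\infty$ and $r=|x|$ with $x\in\R^N$. A pair $(F,D)$ of $m$-forms is \emph{admissible} if $F$ is closed and $D$ is coclosed. We measure the failure of the relation $D=a|F|^{p-2}F$ by the defect in Young's inequality,
$$
\Gamma_a(F,D)=\frac ap|F|^p+\frac{a^{1-p'}}{p'}|D|^{p'}-\langle F,D\rangle\ge0 .
$$

\subsection{Transfer across a shell}

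\begin{lemma}\label{shell}
There is a unit form $F_*\in\Lambda^m$ with the following property. Let $\lambda,\mu>0$ satisfy $\lambda\mu=2^N$ and $\lambda\ne2^m$. Then for each unit $F_0\in\Lambda^m$ sufficiently close to $F_*$ there is a piecewise continuous admissible pair, bounded uniformly in $F_0$, such that
\begin{itemize}
\item $(F,D)=(F_0,F_0)$ for $r>1$;
\item $\langle F,D\rangle=0$ for $\frac12<r<1$;
\item $(F,D)=(\lambda F_*,\mu F_*)$ for $r<\frac12$.
\end{itemize}
The forms $F-F_0$ and $\ast(D-F_0)$ have Lipschitz potentials which vanish for $r\ge1$.
\end{lemma}

\begin{proof}
The substitution $(F,D)\mapsto(\ast D,\ast F)$ exchanges $m$ with $N-m$ and $\lambda$ with $\mu$. So we may assume $2\le m\le N/2$. Put
$$
F_*=2^{-1/2}\bigl(dx^1\wedge\dots\wedge dx^m+dx^{m+1}\wedge\dots\wedge dx^{2m}\bigr).
$$
Since $m\ge2$, this form has no linear factor, that is, $\xi\wedge F_*\ne0$ for every $1$-form $\xi\ne0$. By duality, a form $F$ has no linear factor exactly when the map $\vartheta\mapsto F\wedge\vartheta$ from $\Lambda^{N-m-1}$ to $\Lambda^{N-1}$ is onto. This property is open and is invariant under invertible linear changes of variables.

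Write $\lambda=2^\gamma$, so that $\gamma\ne m$. On the shell $S=\{\frac12\le r\le1\}$ put
$$
F=\tfrac1m\,d\bigl(r^{-\gamma}\iota_xF_*+(2r-1)\,\iota_x(F_0-F_*)\bigr).
$$
The potential agrees with $\frac1m\iota_xF_0$ at $r=1$ and with $\frac\lambda m\iota_xF_*$ at $r=\frac12$. If $F_0=F_*$, then
$$
F=r^{-\gamma}\bigl((F_*)_t+(1-\gamma/m)(F_*)_n\bigr)
$$
with respect to the direction $x/r$. This is a positive multiple of the pullback of $F_*$ by an invertible linear map. Hence $F$ has no linear factor on $S$ whenever $F_0$ is close to $F_*$.

Choose a smooth form $\vartheta_0$ on $S$ which equals $\iota_x{\ast F_0}/(N-m)$ near $r=1$ and $\mu\,\iota_x{\ast F_*}/(N-m)$ near $r=\frac12$. By Stokes' theorem,
$$
\int_SF\wedge d\vartheta_0=|B_1|-\lambda\mu|B_{1/2}|=0 .
$$
Therefore there is an $(N-1)$-form $J\in C^1(S)$, vanishing on $\partial S$, with $dJ=(-1)^{m+1}F\wedge d\vartheta_0$. Its $C^1$ norm is bounded by a H\"older norm of the right side \cite{DM}.

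Apply a smooth right inverse of $\vartheta\mapsto F\wedge\vartheta$ to $J$. This gives $\vartheta_1\in C^1(S)$ which vanishes on $\partial S$ and satisfies $F\wedge\vartheta_1=J$. Then $F\wedge d(\vartheta_0+\vartheta_1)=0$. Set $\ast D=d(\vartheta_0+\vartheta_1)$ on $S$, and extend both potentials by the linear ones on the two sides of $S$.
\end{proof}

\subsection{Lamination}

\begin{lemma}\label{lam}
Let $F,D$ be bounded, piecewise continuous $m$-forms on a shell $O$ with $\langle F,D\rangle\ge0$, and let $\eta>0$. There are Lipschitz forms $\varphi,\psi$ with compact support in $O$ such that $F'=F+d\varphi$ and $D'=D+\delta\psi$ satisfy
\begin{gather*}
\int_O\bigl(|F'|^p+|D'|^{p'}\bigr)\le C(N,p)\int_O\bigl(|F|^p+|D|^{p'}\bigr)+\eta,\\
\int_O\bigl(|F'||D'|-\langle F',D'\rangle\bigr)\le\eta .
\end{gather*}
\end{lemma}

\begin{proof}
By subdividing into small cubes we may assume that $F$ and $D$ are constant. Let $\xi$ be a unit vector, $\chi$ a cutoff, and $\sigma$ a periodic sawtooth function with slopes $\pm1$. Put
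$$
\varphi=j^{-1}\chi\,\sigma(j\,\xi\cdot x)\,\iota_\xi F,\qquad\psi=j^{-1}\chi\,\sigma(j\,\xi\cdot x)\,\xi\wedge D .
$$
For large $j$ this replaces $(F,D)$, on alternating slabs, by the two constant pairs
\begin{equation}\label{split}
(F_t+2F_n,\ D_n)\qquad\text{and}\qquad(F_t,\ D_n+2D_t).
\end{equation}
The errors are bounded, and they can be made arbitrarily small in every $L^q$ with $q<\infty$. The inner products of the pairs \eqref{split} are $2\langle F_n,D_n\rangle$ and $2\langle F_t,D_t\rangle$.

We perform $N$ successive splittings on the slabs. Along each branch we use orthonormal directions $\xi_1,\dots,\xi_N$, chosen so that the inner product stays nonnegative.

Suppose $\xi_1,\dots,\xi_l$ have been used, $l<N$, and complete them to an orthonormal basis. A splitting multiplies each monomial in this basis by a number. Hence there is a set $I\subset\{1,\dots,l\}$ such that every monomial of the current $D$ contains all $\xi_i$ with $i\in I$, and no monomial of the current $F$ contains a $\xi_i$ with $i\le l$, $i\notin I$. Every monomial that contributes to $\langle F,D\rangle$ thus has exactly $m-|I|$ factors among the remaining $N-l$ basis vectors.

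Consequently, the mean of the quadratic form $\xi\mapsto\langle\iota_\xi F,\iota_\xi D\rangle=\langle F_n,D_n\rangle$ over these remaining vectors lies in $[0,\langle F,D\rangle]$. The quadratic form takes this mean value at some unit vector $\xi_{l+1}$ in their span. For this direction both pairs \eqref{split} have nonnegative inner product.

After $N$ steps, $F$ contains only monomials with indices in $I$, and every monomial of $D$ contains all indices in $I$. So either $F=0$, or $D=0$, or both are multiples of one monomial. In each case $\langle F,D\rangle=|F||D|$. The norms have grown by a factor of at most $2^N$, and both estimates follow.
\end{proof}

\subsection{The concentrating coefficient}

\begin{proposition}\label{conc}
Let $0<\eta<1$, let $T\ge2$ be an integer, and put $\varrho=4^{-T}$. For every unit $F_0$ in a fixed neighbourhood of $F_*$ there are a measurable $a:B_1\to[\Lambda^{-1},\Lambda]$, where $\Lambda=(T/\eta)^C$, and an admissible pair $(F,D)$ such that:
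\begin{enumerate}
\item[(a)] $F-F_0$ and $\ast(D-F_0)$ have Lipschitz potentials which vanish outside $B_1$;
\item[(b)] $a=1$ and $F=\varrho^{-N/p}F_*$ in $B_\varrho$;
\item[(c)] $\int_{B_1}(|F|^p+|D|^{p'})\le CT$ and $\int_{B_1}\Gamma_a(F,D)\le\eta$.
\end{enumerate}
The neighbourhood and the constant $C$ depend only on $N,m,p$.
\end{proposition}

\begin{proof}
Fix $\lambda_1,\lambda_2\ne2^m$ with $\lambda_1\lambda_2=4^{N/p}$. Apply Lemma \ref{shell}, suitably rescaled, on $2T$ consecutive dyadic shells. Use $\lambda_1$ and $\lambda_2$ alternately, and take $F_*$ in place of $F_0$ after the first shell. The resulting pair equals $(\varrho^{-N/p}F_*,\varrho^{-N/p'}F_*)$ in $B_\varrho$, so $\Gamma_1=0$ there. In $O=\{\varrho<r<1\}$ it satisfies
$$
\langle F,D\rangle=0,\qquad |F|^p+|D|^{p'}\le Cr^{-N}.
$$

Modify this pair in $O$ by Lemma \ref{lam}, with $\eta/2$ in place of $\eta$, and keep the notation $(F,D)$. The first estimate in (c) holds. In $O$ let $a$ be the point of $[\Lambda^{-1},\Lambda]$ closest to $|D|/|F|^{p-1}$, with $a=\Lambda$ where $F=0$. Then
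$$
\Gamma_a(F,D)\le|F||D|-\langle F,D\rangle+\Lambda^{-1}|F|^p+\Lambda^{1-p'}|D|^{p'} .
$$
This gives the second estimate in (c) if the exponent in the definition of $\Lambda$ is large enough.
\end{proof}

\section{Applications}\label{s5}

\subsection{Autonomous integrands}

\begin{proof}[Proof of Theorem \ref{B}]
Take case (I) of Theorem \ref{tool}, and let $f$ be given by Proposition \ref{ext}. By \eqref{XY}, $r^{-\eps}Z=\nabla U$ for a map $U:\R^3\to\R^2$ which is homogeneous of degree $1-\eps$. In $B_1$ we have $\nabla f(\nabla U)=r^{-\eps}\Sigma$, and both rows of this matrix are divergence free. So $U$ is a minimizer, and $|\nabla U|\approx r^{-\eps}$ because $Z$ does not vanish.

For larger $n$ and $M$ we add dummy variables and zero components, and add to $f$ the squares of the new matrix entries. Regularity for $n\le2$ and for $M=1$ is classical, see \cite{Giu,Moo}.
\end{proof}

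\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{reg} it remains to treat $1\le k\le N-3$. Use coordinates $(x,y)\in\R^3\times\R^{N-3}$, and let $r=|x|$. Put $\Upsilon=dy^2\wedge\dots\wedge dy^k$, with $\Upsilon=1$ if $k=1$. We identify vectors in $\R^3$ with $1$-forms and write $\ast_3$ for the Hodge star of $\R^3$. The map
$$
\mathcal J:\R^6\to\Lambda^{k+1},\qquad\mathcal J(E,B)=E\wedge dy^1\wedge\Upsilon+(\ast_3B)\wedge\Upsilon,
$$
is a linear isometry onto its image. For fields depending only on $x$,
\begin{equation}\label{max}
\mathcal J(\nabla u,\curl A)=d\bigl(u\,dy^1\wedge\Upsilon+A\wedge\Upsilon\bigr),
\end{equation}
and $\mathcal J(E,B)$ is coclosed whenever $\dv E=0$ and $\curl B=0$.

Take case (II) of Theorem \ref{tool}, and let $f_0$ be given by Proposition \ref{ext}. The integrand
$$
f(F)=f_0(\mathcal J^TF)+\tfrac12|F-\mathcal J\mathcal J^TF|^2
$$
is regular on $\Lambda^{k+1}$. By \eqref{XY} and \eqref{max} there is a $k$-form $\omega\in W^{1,2}_{\rm loc}$ with $d\omega=r^{-\eps}\mathcal J(X^1,Y^2)$. For $r<1$ its flux is
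$$
\nabla f(d\omega)=r^{-\eps}\mathcal J(Y^1,X^2).
$$
This form is coclosed, because $r^{-\eps}Y^1$ is divergence free and $r^{-\eps}X^2$ is a gradient. Hence $\omega$ is a minimizer, and $|d\omega|\approx r^{-\eps}$.
\end{proof}

\subsection{Measurable coefficients in the intermediate degrees}
Put $V(F)=|F|^{(p-2)/2}F$. We use two known facts. The first is the elementary inequality
\begin{equation}\label{V}
\tfrac1p|F'|^p-\tfrac1p|F|^p-\langle|F|^{p-2}F,F'-F\rangle\ge c\,|V(F')-V(F)|^2 .
\end{equation}
The second is the estimate of Uhlenbeck \cite{Uhl} and Hamburger \cite{Ham}. If $F\in L^p(B_1)$ is closed and $|F|^{p-2}F$ is coclosed, then for some $\alpha=\alpha(N,m,p)>0$
\begin{equation}\label{U}
\|F\|_{C^{0,\alpha}(B_{1/2})}\le C\|F\|_{L^p(B_1)} .
\end{equation}

\begin{theorem}\label{meas}
Let $1\le k\le N-3$, $1<p<\infty$, $0<\beta<N/p$ and $\eta_0>0$. There are a coefficient $a$ on $B_1$, a minimizer $\omega$ of $\int a|d\omega|^p\,dV$, radii $r_j\to0$ and numbers $\ell_j\ge r_j^{-\beta}$ such that
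$$
\fint_{B_{r_j}}|\ell_j^{-1}d\omega-F_*|\le\eta_0\qquad\text{for all }j .
$$
\end{theorem}

\begin{proof}
Let $\mathcal A$ be the $L^p$ closure of $F_*+d\,C_0^\infty(B_1,\Lambda^k)$. We construct coefficients $a_j$ with values in $[\Lambda^{-1},\Lambda]$. We denote by $F_j$ the minimizer of $\int a_j|F|^p$ in $\mathcal A$, and put $D_j=a_j|F_j|^{p-2}F_j$.

We use a small number $\eta$ and a large integer $T$. The numbers $\varrho$ and $\Lambda$ are those of Proposition \ref{conc}, and $\vartheta=(\eta/T)^{C'}$ with a large $C'$. The constants $C,C',C_1$ depend only on $N,k,p$. The induction hypothesis is
\begin{equation}\label{ind}
a_j=1\ \text{ in }B_{r_j},\qquad\fint_{B_{r_j}}|V(F_j/\ell_j)-F_*|^2\le C_1\eta\le1 .
\end{equation}
It holds for $j=0$ with $a_0=1$, $r_0=\ell_0=1$ and minimizer $F_*$.

\smallskip
\emph{The induction step.} If $\eta$ is small, then \eqref{U} and \eqref{ind} show that $F_j(0)/\ell_j$ is close to $F_*$. So $\ell=|F_j(0)|$ lies in $[\ell_j/2,2\ell_j]$, and Proposition \ref{conc} applies to the unit form $E=F_j(0)/\ell$.

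Rescale so that $B_{\vartheta r_j}$ becomes $B_1$ and $\ell$ becomes $1$. By \eqref{U},
$$
|F_j-E|+|D_j-E|\le C\vartheta^\alpha\quad\text{in }B_1 .
$$
Let $a$ and $(\tilde F,\tilde D)$ be given by Proposition \ref{conc} for $E$. Put $a_{j+1}=a$ in $B_1$ and $a_{j+1}=a_j$ elsewhere, and
$$
F'=F_j+\tilde F-E,\qquad D'=D_j+\tilde D-E .
$$
The form $F'$ belongs to the rescaled class $\mathcal A$, and $D'$ is coclosed. The defect $\Gamma_{a_{j+1}}(F',D')$ vanishes outside $B_1$. By (c) and the choice of $C'$,
$$
\int\Gamma_{a_{j+1}}(F',D')\le\eta+C\Lambda^CT\vartheta^\alpha\le2\eta .
$$
Since $D'$ is coclosed, $\int\langle F'-F_{j+1},D'\rangle=0$. Using \eqref{V}, the Euler--Lagrange equation for $F_{j+1}$ and Young's inequality, we get
\begin{equation}\label{err}
c\int a_{j+1}|V(F')-V(F_{j+1})|^2\le\int\frac{a_{j+1}}p\bigl(|F'|^p-|F_{j+1}|^p\bigr)\le\int\Gamma_{a_{j+1}}(F',D')\le2\eta .
\end{equation}
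In $B_\varrho$ we have $a_{j+1}=1$ and $F'=\varrho^{-N/p}F_*+O(\vartheta^\alpha)$. Therefore
$$
\fint_{B_\varrho}|V(\varrho^{N/p}F_{j+1})-F_*|^2\le C\eta .
$$
The constant here does not depend on $C_1$, so we may take it as $C_1$. In the original variables this proves \eqref{ind} for $j+1$, with
$$
r_{j+1}=\vartheta\varrho\,r_j,\qquad\ell_{j+1}=\varrho^{-N/p}\ell .
$$

\smallskip
\emph{Passage to the limit.} Put $e_j=\ell_j^pr_j^N$. Then $e_{j+1}=\ell^p(\vartheta r_j)^N\le2^p\vartheta^Ne_j$, and $e_{j+1}$ is the unit of energy in the rescaling above. By \eqref{err}, (c) and the choice of $C'$,
$$
\|V(F_{j+1})-V(F_j)\|_{L^2}^2\le C(\Lambda+T)\,e_{j+1}\le\eta\,e_j,\qquad e_{j+1}\le\tfrac14e_j .
$$
So $F_j$ converges in $L^p$ to some $F\in\mathcal A$, and $\|V(F)-V(F_j)\|_{L^2}^2\le4\eta e_j$.

Since $a_{j+1}=a_j$ outside $B_{r_j}$, the coefficients converge almost everywhere to a coefficient $a$. The form $a|F|^{p-2}F$ is coclosed. Hence $F=d\omega$ for a minimizer $\omega$, and
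$$
\fint_{B_{r_j}}|V(F/\ell_j)-F_*|^2\le C\eta .
$$
The map $V^{-1}:L^2\to L^p$ is continuous, so this gives the required closeness once $\eta$ is fixed small enough.

Finally, $\ell_j\ge(\frac124^{TN/p})^j$ and $r_j=(\vartheta4^{-T})^j$, where $1/\vartheta$ grows only like a power of $T$. Since $\beta<N/p$, we obtain $\ell_j\ge r_j^{-\beta}$ for large $T$.
\end{proof}

\subsection{One saddle point and the variable exponent}

\begin{lemma}\label{sad}
Let $m\ge2$, $n=N-m\ge1$, $1<p<\infty$ and $0<\beta<\min\{m,\,n/(p-1)\}$. There are a positive function $a$ and an $m$-form $F\in L^p_{\rm loc}(\R^N)$, both smooth outside the origin, with the following properties. They are homogeneous of degrees $0$ and $-\beta$. The form $F$ is closed, $a|F|^{p-2}F$ is coclosed, and $\langle F,dx^1\wedge\dots\wedge dx^m\rangle>0$ outside the origin.
\end{lemma}

\begin{proof}
Write $x=(\bar x,\hat x)\in\R^m\times\R^n$, $r=|x|$ and $t=|\bar x|^2/r^2$. Let $d\bar x$ and $d\hat x$ be the volume forms of the two factors. Put
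$$
\beta'=\beta(p-1),\qquad\gamma=m-\beta>0,\qquad\gamma'=n-\beta'>0,
$$
and define the positive functions
$$
c(t)=m(1-t)+\frac{\gamma\gamma'}n\,t,\qquad\tilde c(t)=\frac{\gamma\gamma'}{c(t)} .
$$
Since $c(0)=m$ and $\tilde c(1)=n$, there are positive $g,h\in C^\infty[0,1]$ with
$$
\frac{g'}g=\frac{c-m}{2t},\qquad\frac{h'}h=\frac{n-\tilde c}{2(1-t)} .
$$
Set $F=d(r^{-\beta}g(t)\,\iota_{\bar x}d\bar x)$ and $G=d(r^{-\beta'}h(t)\,\iota_{\hat x}d\hat x)$. These forms are smooth outside the origin. They are closed in $\R^N$, because their potentials belong to $W^{1,1}_{\rm loc}$. Also $\beta p=\beta+\beta'<N$, so $F\in L^p_{\rm loc}$.

For $0<t<1$ we have
$$
F=du\wedge\frac{\iota_{\bar x}d\bar x}{|\bar x|^m},\qquad G=dv\wedge\frac{\iota_{\hat x}d\hat x}{|\hat x|^n},\qquad u=r^\gamma t^{m/2}g,\qquad v=r^{\gamma'}(1-t)^{n/2}h .
$$
Here $\partial_t\log u=c/(2t)$, $\partial_t\log v=-\tilde c/(2(1-t))$ and $|\nabla t|^2=4t(1-t)r^{-2}$. It follows that
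$$
\nabla\log u\cdot\nabla\log v=r^{-2}(\gamma\gamma'-c\tilde c)=0 .
$$
The functions $u$ and $v$ depend only on the two variables $|\bar x|$ and $|\hat x|$, so $G$ is parallel to $\ast F$. The same formulas give
\begin{gather*}
|F|=r^{-\beta}g\sqrt{\gamma^2t+c^2(1-t)},\qquad|G|=r^{-\beta'}h\sqrt{\gamma'^2(1-t)+\tilde c^2t},\\
\langle F,d\bar x\rangle=r^{-\beta}g\bigl(\gamma t+c(1-t)\bigr).
\end{gather*}
Thus $a=|G|/|F|^{p-1}$ is a smooth positive function of $t\in[0,1]$. Since $\R^N\setminus\{0\}$ is connected, $G=\pm\ast(a|F|^{p-2}F)$ with a constant sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Proposition \ref{reg} gives (iii)$\Rightarrow$(i), and (i)$\Rightarrow$(ii) is obvious. If (iii) fails, there are two cases.

In the first case $1\le k\le N-3$ and $p<N$. Fix $\chi\in C_0^\infty(B_1)$ with $\int\chi=1$, and apply Theorem \ref{meas} with $1<\beta<N/p$ and small $\eta_0$. Then
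$$
\Bigl|\int\chi(x/r_j)\,d\omega\,dV\Bigr|\ge\tfrac12r_j^{N-\beta},
$$
and Lemma \ref{pot}(b) shows that (ii) fails.

In the second case $k=N-2\ge1$ and $p<2$. Lemma \ref{sad} applies with $n=1$ and some $\beta>1$. Lemma \ref{pot}(b), with a nonnegative $\chi$, again shows that (ii) fails.

The last assertion of the theorem follows from Theorem \ref{meas}, applied with a slightly larger positive $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Since $m\ge2$ and $p_0-1<N-m$, Lemma \ref{sad} applies with $p=p_0$ and some $\beta>1$. In a small ball $B$ centred at the origin put
$$
p(x)=p_0+\frac{\log a(x)}{\log|F(x)|},\qquad p(0)=p_0 .
$$
Then $|F|^{p(x)-2}F=a|F|^{p_0-2}F$ is coclosed, and $|F|^{p(x)}=a|F|^{p_0}$ is integrable. So $F=d\omega$ for a minimizer $\omega$. By homogeneity,
$$
|p(x)-p_0|\le\frac C{\log(1/|x|)},\qquad|\nabla p(x)|\le\frac C{|x|\log(1/|x|)} .
$$
Use the second bound if $|x-y|\le|x|/2$ and the first bound otherwise. This gives $|p(x)-p(y)|\le C/\log(1/|x-y|)$, so $p$ is log-H\"older continuous. By Lemma \ref{pot}(b), no potential of $F$ is bounded near the origin.
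\end{proof}

\end{document}
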